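\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathrm{Z}}
\newcommand{\Zb}{\overline{\mathrm{Z}}}
\newcommand{\Cen}{\mathrm{C}}
\newcommand{\Nor}{\mathrm{N}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\GEN}[1]{\langle #1\rangle}
\newcommand{\sEnd}{\underline{\mathrm{End}}}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
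\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cores}{cor}
\newcommand{\tB}{\tilde B}
\newcommand{\tC}{\tilde C}
\newcommand{\tD}{\tilde D}
\newcommand{\tE}{\tilde E}
\newcommand{\tG}{\tilde G}
\newcommand{\tP}{\tilde P}
\newcommand{\tb}{\tilde b}
\newcommand{\te}{\tilde e}
\newcommand{\tj}{\tilde\jmath}
\newcommand{\tv}{\tilde v}
\newcommand{\tx}{\tilde x}

\title[Invariants of defect groups determined by block algebras]{On invariants of defect groups determined by block algebras: centers and centralizers in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a block of a finite group over an algebraically closed field $k$ of odd characteristic $p$, with defect group $D$. We prove that the isomorphism type of the center of $D$ is preserved by every stable equivalence of Morita type, and so by Morita and derived equivalences. Such an equivalence also transfers the group algebra of the centralizer of a maximal elementary abelian normal subgroup of $D$. In particular, if the elements of order $p$ in $D$ are central, then $B$ determines $kD$, and the Blockwise Modular Isomorphism Problem for $D$ reduces to the classical one. We also solve the blockwise problem for metacyclic defect groups.
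\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $G$ be a finite group and let $B$ be a block of $kG$ with defect group $D$. The $p$-group $D$ governs much of the representation theory of $B$, but its definition refers to $G$. This raises the following question.
\begin{quote}
How much of $D$ can be recovered from the module category of $B$?
\end{quote}
We call a feature of $D$ a \emph{Morita invariant} if it is shared by the defect groups of all blocks Morita equivalent to $B$. We call it a \emph{stable invariant} if the same holds for stable equivalences of Morita type. Stable invariants are preserved by derived equivalences and by Morita equivalences. The strongest form of the question was posed by Navarro and Sambale \cite[Question~1.1]{NS}.
\begin{quote}
\textbf{Blockwise Modular Isomorphism Problem}: Is the isomorphism type of $D$ a Morita invariant?
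\end{quote}
For $p$-groups this is the classical Modular Isomorphism Problem. Hence the answer is negative for $p=2$ \cite{GMR}, while for odd $p$ it is not known.

Few invariants are available for arbitrary blocks. The order, the exponent and the $p$-rank of $D$ are Morita invariants; see \cite{Kul,Bes90} and the introduction of \cite{NS}. Bessenrodt \cite{Bes89} recovered $D$ under the assumption that it is known to be abelian. Navarro and Sambale solved the problem for blocks of defect at most $3$, and they treated metacyclic defect groups over a valuation ring. Recently Zhang and Zhou \cite{ZZ} showed that a block Morita equivalent to the group algebra of a $p$-group is nilpotent, which reduces the problem for nilpotent blocks to the classical one. Much more is known when the equivalence has an endopermutation source \cite{Puig99}. We make no such assumption.

One of the oldest facts about the classical problem is that the group algebra of a $p$-group determines the center of the group \cite[Lemma~14.2.7]{Pas}. Our first result establishes this for all blocks in odd characteristic.

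\begin{maintheorem}\label{ThmA}
Let $p$ be odd and let $B$ and $\tB$ be blocks of finite groups over $k$, with defect groups $D$ and $\tD$. If $B$ and $\tB$ are stably equivalent of Morita type, then $\ZZ(D)\cong\ZZ(\tD)$.
\end{maintheorem}

Our next result concerns a subgroup of $D$ which need not be abelian, and it recovers the whole group algebra of that subgroup.

\begin{maintheorem}\label{ThmB}
Under the hypotheses of Theorem~\ref{ThmA}, let $E$ be maximal among the elementary abelian normal subgroups of $D$. Then $\tD$ has a subgroup $\tE\cong E$ such that
\[
k\Cen_D(E)\cong k\Cen_{\tD}(\tE).
\]
\end{maintheorem}

In fact we obtain a Morita equivalence between the corresponding blocks of the centralizers; see Theorem~\ref{LocalMorita}. Recall that, for $p$ odd, a $p$-group is \emph{$p$-central} if all its elements of order $p$ are central. Such groups have unbounded derived length.

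\begin{maincorollary}\label{CorC}
Under the hypotheses of Theorem~\ref{ThmA}, if $D$ is $p$-central then $kD\cong k\tD$.
\end{maincorollary}

Thus, for $p$-central $D$, every invariant of the algebra $kD$ is a stable invariant, and the blockwise problem for $D$ is equivalent to the classical problem for $D$ over $k$. The two theorems together also reach groups that are not $p$-central.

\begin{maincorollary}\label{CorD}
Let $p$ be odd and let $B$ and $\tB$ be Morita equivalent blocks over $k$. If a defect group of $B$ is metacyclic, then it is isomorphic to the defect groups of $\tB$.
\end{maincorollary}

\begin{maincorollary}\label{CorE}
Let $F$ be a field of odd characteristic $p$ and let $G$ and $\tG$ be finite groups with $FG\cong F\tG$. Then the Sylow $p$-subgroups of $G$ and $\tG$ have isomorphic centers.
\end{maincorollary}

As a special case, for odd $p$ the algebra $FG$ determines whether the Sylow $p$-subgroups of $G$ are abelian. This was asked in \cite[p.~14]{Bes90} and proved for $p$-solvable groups in \cite{NS}. We do not decide whether our results hold for $p=2$. Nor do we solve the blockwise problem in full for odd $p$, which would include the classical one.

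The strategy loosely resembles that of Garc\'ia-Lucas, del R\'io and Stanojkovski \cite{GRS}. For a $p$-group $G$ with $G'$ cyclic and $p$ odd, they describe $\Cen_G(G')$ by a condition on $p$-th powers. Their Transfer Lemma carries that condition along any algebra isomorphism, and invariants of the centralizer are then read off from commutative quotients. Here the centralizer of an elementary abelian subgroup $E$ is described by one sufficiently general unit $u\in kE$ with $u^p=1$. An equivalence need not send $E$ to a subgroup, but it does carry the action of $u$. This leads to a Transfer Lemma for blocks, whose proof is different from that in \cite{GRS}.

Three ideas are borrowed. Lemma~\ref{Localize} is a version of a theorem of Benson \cite{Ben95}. Lemma~\ref{TraceLemma} rests on an observation of Carlson and Iyengar \cite{CI} about Bockstein classes. The proof of Theorem~\ref{ThmB} is a local version of Linckelmann's argument \cite{Lin96} that a stable equivalence of Morita type between group algebras of $p$-groups sends the trivial module to an endotrivial one. The classification of finite simple groups is not used.

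Section~\ref{SecPrelim} fixes notation and collects what we need on varieties and blocks. In Section~\ref{SecLinked} we prove the Transfer Lemma (Lemma~\ref{Transfer}) and study the correspondence that it defines. The main results are proved in Section~\ref{SecProofs}.

\section{Notation and preliminaries}\label{SecPrelim}

Throughout, $k$ is algebraically closed of odd characteristic $p$, groups are finite and modules are finite dimensional. The letter $\Gamma$ denotes an arbitrary finite group, and $\lambda:k\Gamma\to k$ takes the coefficient of $1$. We write $\len(T)$ for the composition length of a module $T$ and $\rk E$ for the rank of an elementary abelian $p$-group $E$. The symbols $\sHom$ and $\sEnd$ refer to the stable category. A $(k\Gamma_1,k\Gamma_2)$-bimodule is viewed as a module for $\Gamma_1\times\Gamma_2$ via $(g_1,g_2)x=g_1xg_2^{-1}$.

Let $V_\Gamma$ be the maximal ideal spectrum of $H^{\ev}(\Gamma,k)$, and let $V_\Gamma(X)$ be the support variety of a module $X$. We fix a group $R=\GEN{u}$ of order $p$. Then $H^{\ev}(R,k)=k[\eta]$, where $\eta$ is the Bockstein of the class dual to $u$, and $V_R=k$.

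Let $E$ be elementary abelian with basis $x_1,\dots,x_r$. The Bocksteins $\xi_1,\dots,\xi_r$ of the dual basis identify $V_E$ with $k^r$. For $0\ne v=(a_1^p,\dots,a_r^p)\in V_E$ put
\[
u_v=1+\sum_i a_i(x_i-1).
\]
Then $u_v^p=1$. To \emph{restrict a $kE$-module along $v$} is to let $u$ act on it as $u_v$. Whenever we pass from $E$ to a larger elementary abelian group we extend the chosen basis, so that $u_v$ does not change. Let $V_E^+$ be the complement in $V_E$ of the subspaces $V_{E_0}$ with $E_0<E$. An automorphism of $E$ that fixes a point of $V_E^+$ is trivial.

The next two propositions list standard results.

\begin{proposition}\label{Varieties}
Let $X$ and $Y$ be $k\Gamma$-modules and let $K\le\Gamma$.
\begin{enumerate}[label=$(\arabic*)$]
\item The dimension of $V_\Gamma(X)=V_\Gamma(X^*)$ is the complexity of $X$, and $X$ is projective if and only if $V_\Gamma(X)=0$. If $\Gamma$ is a $p$-group, then $V_\Gamma(X)$ is the support of $H^*(\Gamma,X)$.
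\item We have $V_\Gamma(X\otimes Y)=V_\Gamma(X)\cap V_\Gamma(Y)$. The $H^{\ev}(\Gamma,k)$-module $\Ext^*_{k\Gamma}(X,Y)$ is finitely generated and supported in this intersection. If the intersection is $0$, then $\sHom(X,Y)=0$.
\item The map $V_K\to V_\Gamma$ is finite. Restriction and induction of modules correspond to taking preimages and images of varieties.
\item\label{Carlson} If $V_\Gamma(X)$ is the union of two closed homogeneous subsets meeting in $0$, then $X$ is a direct sum of two modules having these as their varieties.
\item\label{Quillen} Every point of $V_\Gamma$ is the image of some $v\in V_E^+$, with $E\le\Gamma$ elementary abelian, and the pair $(E,v)$ is unique up to conjugacy.
\item\label{Rank} Let $\Gamma=E$ be elementary abelian, let $0\neq v\in V_E$ and let $u'\in kE$ be congruent to $u_v$ modulo the square of the radical. Then $X$ is free over $\GEN{u'}$ if and only if $v\notin V_E(X)$. Restriction along $v$ maps $\zeta\in H^{2n}(E,k)$ to $\zeta(v)\eta^n$.
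\item\label{Generic} Let $\Gamma=E$ be elementary abelian. For $v$ outside a proper closed subset of $V_E$, restriction along $v$ satisfies $\End_k(X)|_R\cong\End_k(X|_R)$.
\end{enumerate}
\end{proposition}

For a $p$-subgroup $Q$ of $\Gamma$, let $\Br_Q:(k\Gamma)^Q\to k\Cen_\Gamma(Q)$ be the Brauer homomorphism. If $b$ is a block algebra with defect group $P$, we put
\[
\Zb(b)=\ZZ(b)/(\ZZ(b)\cap\ker\Br_P).
\]

\begin{proposition}\label{Blocks}
Let $b$ be a block of $k\Gamma$, let $(P,e_P)$ be a maximal Brauer pair of $b$ and let $(Q,e)$ be a Brauer pair of $b$ with $Q$ abelian.
\begin{enumerate}[label=$(\arabic*)$]
\item\label{Source} There is a source idempotent $j$ of $b$ which commutes with $Q$ and satisfies $\Br_Q(j)e=\Br_Q(j)$. All source idempotents of $b$ are conjugate under units of $b$, and $p\nmid\dim jT$ for some $b$-module $T$.
\item\label{LocalDefect} Each defect group of $k\Cen_\Gamma(Q)e$ equals $\Cen_{P_1}(Q)$ for some defect group $P_1\ge Q$ of $b$. If $(Q,e)\le(P,e_P)$ and $Q$ is normal in $P$, then $\Cen_P(Q)$ is a defect group of $k\Cen_\Gamma(Q)e$. Every Brauer pair $(Q_1,e_1)$ of $k\Cen_\Gamma(Q)e$ with $Q\le Q_1$ is a Brauer pair of $b$.
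\item\label{Reduced} Let $j\in b^P$ be a source idempotent associated with $e_P$, and put $j_0=\Br_P(j)$. Then $j_0k\Cen_\Gamma(P)j_0=k\ZZ(P)j_0\cong k\ZZ(P)$. The map $z\mapsto\Br_P(z)j_0$ induces an isomorphism $\Zb(b)\cong(k\ZZ(P))^I$, where $I=\Nor_\Gamma(P,e_P)/P\Cen_\Gamma(P)$ has order prime to $p$.
\item\label{Puig} If $b$ is nilpotent, then $jbj\cong\End_k(V)\otimes kP$ as interior $P$-algebras, for $j$ as in \ref{Reduced} and some $kP$-module $V$.
\end{enumerate}
\end{proposition}

\begin{remark}{\rm
The first six parts of Proposition~\ref{Varieties} can be found in \cite[Chapter~5]{Ben}. Part \ref{Carlson} is due to Carlson \cite{Car}, part \ref{Quillen} to Quillen, and part \ref{Rank} to Carlson and to Avrunin and Scott. Part \ref{Generic} expresses that the generic Jordan type is compatible with duals and tensor products \cite[Section~4]{FPS}. For Proposition~\ref{Blocks} see \cite[Chapters~6 and 8]{Lin18} or \cite{The}. Its last part is Puig's theorem \cite{Puig88}.
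}\end{remark}

A Brauer pair $(E,e)$ of $b$ is \emph{elementary} if $E$ is a non-trivial elementary abelian group. It is \emph{full} if, moreover, $E$ contains all the elements of order $p$ of a defect group of $k\Cen_\Gamma(E)e$. If $(E,e)$ is elementary, then the block $k\Cen_\Gamma(E)e$ has a full pair $(E_1,e_1)$ with $E\le E_1$: take an elementary pair with $E_1\ge E$ as large as possible. This is also a full pair of $b$.

If $a\in(k\Gamma)^E$, then $a-\Br_E(a)$ is a linear combination of sums over conjugation orbits of length divisible by $p$. Hence the traces on any $k\Gamma$-module $T$ satisfy
\begin{equation}\label{TraceBrauer}
\tr_T(a)=\tr_T(\Br_E(a)).
\end{equation}

\begin{lemma}\label{Full}
Let $(E,e)$ be a full pair of a block $b$ of $k\Gamma$. Put $C=\Cen_\Gamma(E)$ and let $P$ be a defect group of $kCe$.
\begin{enumerate}[label=$(\arabic*)$]
\item\label{FullNil} The block $kCe$ has a unique simple module. If $f\in kCe$ is a primitive idempotent, there is an isomorphism $fkCf\cong kP$ mapping $zf$ to $z$ for all $z\in E$. The variety of every $kCe$-module is contained in $V_E\subseteq V_C$.
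\item\label{FullDim} Let $j$ be a source idempotent of $b$. There is an integer $m$ prime to $p$ such that $\dim jT\equiv m\len(eT)\bmod p$ for all $k\Gamma$-modules $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{FullNil} If $Q\le P$, then the elements of order $p$ of $Q$ are central in $C$. As $p$ is odd, every $p'$-element of $\Nor_C(Q)$ centralizes $Q$ \cite[IV.5.12]{Hup}. So $kCe$ is nilpotent and Proposition~\ref{Blocks}\ref{Puig} applies. The central $p$-subgroup $E$ acts on $V$ by scalars, hence trivially, which gives the required isomorphism. The last claim holds because every $kCe$-module is relatively $P$-projective.

\ref{FullDim} Choose $j$ as in Proposition~\ref{Blocks}\ref{Source}, with $Q=E$, and write $\Br_E(j)$ as a sum of $m$ orthogonal primitive idempotents of $kCe$. The congruence follows from \eqref{TraceBrauer}. Since $p\nmid\dim jT$ for some $T$, we have $p\nmid m$.
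\end{proof}

\begin{lemma}\label{Form}
Let $b$ be a block with defect group $P$ and source idempotent $j$. Every ideal of $\ZZ(b)$ on which $z\mapsto\lambda(zj)$ vanishes is contained in $\ker\Br_P$.
\end{lemma}

\begin{proof}
With the notation of Proposition~\ref{Blocks}\ref{Reduced} we have $\lambda(zj)=\lambda(\Br_P(z)j_0)$. An idempotent equals its $p^n$-th power for all $n$, so modulo commutators it is a combination of $p$-regular elements. Hence $\lambda(xj_0)=0$ for $1\ne x\in\ZZ(P)$. As $\lambda$ is non-degenerate on $j_0k\Cen_\Gamma(P)j_0$, it follows that $\lambda(j_0)\neq0$. So our linear form induces on $(k\ZZ(P))^I$ a non-zero multiple of the coefficient of $1$. This form is non-degenerate, because the orbits of $I$ have length prime to $p$.
\end{proof}

Let $X$ be a $k\Gamma$-module. The trace $\End_k(X)\to k$ induces an $H^*(\Gamma,k)$-linear map
\[
\tr:\Ext^*_{k\Gamma}(X,X)=H^*(\Gamma,\End_k(X))\longrightarrow H^*(\Gamma,k),
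\]
which commutes with restriction to subgroups. Suppose that $\Gamma=E$ is elementary abelian and $0\ne v\in V_E$. If $a\in\Ext^{2n}_{kE}(X,X)$, then its restriction along $v$, viewed in Tate cohomology, equals $\eta^na(v)$ for a unique $a(v)\in\sEnd_{kR}(X)$. The map $a\mapsto a(v)$ is multiplicative. The ordinary trace is well defined on $\sEnd_{kR}(X)$. It vanishes on the nilpotent elements of this algebra, since $\tr(\varphi^p)=\tr(\varphi)^p$.

The next lemma needs a proof because $u_v$ is not a group element.

\begin{lemma}\label{TraceLemma}
If $n\geq1$ and $a\in\Ext^{2n}_{kE}(X,X)$, then $\tr(a)(v)=\tr(a(v))$ for all $0\ne v\in V_E$.
\end{lemma}

\begin{proof}
For a $kE$-bimodule $N$, consider the two composites
\begin{align*}
\rho_1&:\HH^*(kE,N)\cong H^*(E,N)\longrightarrow H^*(R,N),\\
\rho_2&:\HH^*(kE,N)\longrightarrow\HH^*(kR,N)\cong H^*(R,N),
\end{align*}
where the arrows are restrictions along $v$. In the first line $E$ acts on $N$ by conjugation and this action is restricted along $v$. In the second line $u$ acts as conjugation by $u_v$. Both maps are natural in $N$. For $N=\End_k(X)$ we have
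\[
\tr\rho_1(a)=\tr(a)(v)\,\eta^n\qquad\text{and}\qquad\tr\rho_2(a)=\tr(a(v))\,\eta^n.
\]
The trace on $\End_k(X)$ is the composite of $\lambda$ with the bimodule homomorphism $\End_k(X)\to kE$ given by $\varphi\mapsto\sum_{g\in E}\tr(\varphi g^{-1})g$. So it is enough to show that $\rho_1=\rho_2$ in even degrees when $N=kE$.

In this case both maps are homomorphisms of $kE$-algebras
\[
kE\otimes H^*(E,k)\longrightarrow kE\otimes H^*(R,k).
\]
As $p$ is odd, both annihilate products of two classes of degree $1$. It remains to consider the classes $\xi_i$. Write $v=(a_1^p,\dots,a_r^p)$ and $t_l=x_l-1$, so that $\rho_1(\xi_i)=a_i^p\eta$. As a Hochschild class, $\xi_i$ is represented by the square-zero extension
\[
k[t_1,\dots,t_r]/(t_i^{2p},\ t_l^p\ (l\ne i))\longrightarrow kE,
\]
whose kernel is freely generated by $t_i^p$. In this extension $(\sum_la_lt_l)^p=a_i^pt_i^p$. Since $\eta$ is represented in the same way by $k[t]/(t^{2p})$, we obtain $\rho_2(\xi_i)=a_i^p\eta$.
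\end{proof}

Now let $N$ be a $(kR,k\Gamma)$-bimodule which is projective over $k\Gamma$. Its variety in $V_{R\times\Gamma}=k\times V_\Gamma$ meets $0\times V_\Gamma$ only in $0$, and so has dimension at most $1$. Therefore the set
\[
\Sigma_\Gamma(N)=\{y\in V_\Gamma:(1,y)\in V_{R\times\Gamma}(N)\}
\]
is finite. By Proposition~\ref{Varieties}\ref{Carlson}, up to a projective summand we have
\[
N=\bigoplus_{y\in\Sigma_\Gamma(N)}N_y,\qquad\Sigma_\Gamma(N_y)=\{y\}.
\]
There are no non-zero stable homomorphisms between components belonging to different points. In particular, $N\mapsto N_y$ is a functor on the stable category of such bimodules.

\begin{lemma}\label{Formula}
Let $E$ be elementary abelian, let $N$ be a $(kE,k\Gamma)$-bimodule which is projective over $k\Gamma$, and let $T$ be a $k\Gamma$-module. For $\zeta\in H^{2n}(\Gamma,k)$ with $n\ge1$, let $\hat\zeta$ be the self-extension of $N\otimes_{k\Gamma}T$ induced by the action of $\zeta$ on $T$. Restrict $N$ along $0\ne v\in V_E$. Then $\hat\zeta(v)$ preserves each summand $N_y\otimes_{k\Gamma}T$, and
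\begin{equation}\label{TraceFormula}
\tr(\hat\zeta)(v)=\sum_{y\in\Sigma_\Gamma(N)}\dim(N_y\otimes_{k\Gamma}T)\,\zeta(y).
\end{equation}
\end{lemma}

\begin{proof}
The first claim is clear. The class $\zeta-\zeta(y)\eta^n$ vanishes on the variety of $N_y$, so it acts nilpotently on $N_y$. For $k\Gamma$-modules $Z$ there are natural isomorphisms
\[
(N_y\otimes Z)\otimes_{k\Gamma}T\cong N_y\otimes_{k\Gamma}(Z\otimes T).
\]
Hence the actions of $\zeta$ on $N_y$ and on $T$ induce the same self-extension of $N_y\otimes_{k\Gamma}T$. It follows that $\hat\zeta(v)-\zeta(y)$ is nilpotent on this summand. Now apply Lemma~\ref{TraceLemma}.
\end{proof}

The last two lemmas of this section show how a point of $V_E^+$ singles out the centralizer of $E$.

\begin{lemma}\label{Localize}
Let $E\le\Gamma$ be elementary abelian, $v\in V_E^+$ and $C=\Cen_\Gamma(E)$. Let $N$ be a $(kR,k\Gamma)$-bimodule, projective over $k\Gamma$, such that $\Sigma_\Gamma(N)$ consists of the image of $v$. Put $Y=(N|_{R\times C})_v$.
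\begin{enumerate}[label=$(\arabic*)$]
\item The natural map $Y\otimes_{kC}k\Gamma\to N$ is a stable isomorphism, and it induces an isomorphism $\sEnd(Y)\cong\sEnd(N)$.
\item If $N=Nc$ for a central idempotent $c$ of $k\Gamma$, then $Y(1-\Br_E(c))$ is projective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Mackey's formula, $Y\otimes_{kC}k\Gamma$ restricts to $R\times C$ as $Y\oplus Y'$. Here $Y'$ is a sum of modules induced from restrictions of $Y\otimes g$ to $R\times(C\cap C^g)$, with $g\notin C$.

Suppose that $v\in\Sigma_C(Y')$. Then, for one such $g$, some point of $V_{C\cap C^g}$ maps to $v$ in $V_C$ and to $v^g$ in $V_{C^g}$. Represent this point as in Proposition~\ref{Varieties}\ref{Quillen}. Since $E$ and $E^g$ are central in $C$ and $C^g$, the representative equals both $(E,v)$ and $(E^g,v^g)$. Thus $g\in C$, a contradiction.

So the natural map is an isomorphism on the components at $v$. The set $\Sigma_\Gamma$ of its cone therefore does not contain the image of $v$. It contains no other point either, so the cone is projective. By adjunction,
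\[
\sEnd(N)\cong\sHom(Y,Y\oplus Y')=\sEnd(Y).
\]

(2) The element $1-\Br_E(c)$ acts on $N$ as $c-\Br_E(c)$, which is a sum of relative traces from proper subgroups $E_0$ of $E$. Hence the restriction of $N(1-\Br_E(c))$ to $R\times E$ is a summand of a sum of modules induced from the groups $R\times E_0$. Its variety does not contain $(1,v)$.
\end{proof}

\begin{lemma}\label{BrauerQuotient}
Let $1\ne E\le\Gamma$ be elementary abelian, $v\in V_E^+$ and $C=\Cen_\Gamma(E)$. Let $u$ act on $k\Gamma$ as conjugation by $u_v$. Then the inclusion induces an algebra isomorphism $kC\cong\hat H^0(R,k\Gamma)$, under which the class of $a\in(k\Gamma)^E$ corresponds to $\Br_E(a)$.
\end{lemma}

\begin{proof}
The group $R$ acts trivially on $kC$, so it suffices to show that $k[EgE]$ is free over $kR$ for $g\notin C$. As a module for $E\times E$, it is the permutation module with stabilizer $\{(x,x^g):x\in E\cap gEg^{-1}\}$. Its variety contains $(v,v)$ only if $g$ normalizes $E$ and fixes $v$, that is, only if $g\in C$. Conjugation by $u_v$ is the action of a unit of $k[E\times E]$ which is congruent to $u_{(v,v)}$ modulo the square of the radical. Now use Proposition~\ref{Varieties}\ref{Rank}.
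\end{proof}

\section{Linked points of stably equivalent blocks}\label{SecLinked}

\noindent\fbox{\begin{minipage}{0.96\textwidth}
\emph{From now on, $B$ and $\tB$ are blocks of $kG$ and $k\tG$ with non-trivial defect groups $D$ and $\tD$, and $M$ is an indecomposable $(\tB,B)$-bimodule inducing a stable equivalence of Morita type.}
\end{minipage}}
\medskip

Thus $M$ is projective on each side, the inverse equivalence is induced by $M^*$, and the structural map $\tB\to\End_{kG}(M)$ is a split injection of bimodules with projective cokernel. Any stable equivalence of Morita type between non-simple blocks can be brought into this form; see \cite[Section~4.14]{Lin18}. Moreover $|D|=|\tD|$, since this number is the exponent of the stable Grothendieck group \cite{Bro}. The situation is symmetric, so everything we prove also holds with the two blocks interchanged.

A \emph{point} of $B$ is a triple $x=(E,e,v)$, where $(E,e)$ is an elementary pair of $B$ and $v\in V_E^+$. It is \emph{full} if $(E,e)$ is. Given $x$, we write
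\[
C=\Cen_G(E),\qquad b=kCe,
\]
and we let $P$ be a defect group and $j\in b^P$ a source idempotent of $b$. For a point $\tx=(\tE,\te,\tv)$ of $\tB$ we use the same letters with a tilde. We say that $x$ and $\tx$ are \emph{linked} if
\[
(\tv,v)\in V_{\tE\times E}(\te Me).
\]
Since $eM^*\te$ is the dual of $\te Me$, the bimodule $M^*$ defines the same relation.

\begin{lemma}[Transfer Lemma]\label{Transfer}
Every point $\tx$ of $\tB$ is linked to a point $x$ of $B$, which is unique up to conjugacy in $G$. Restrict the left action on $M$ along $\tv$ and, for a non-zero idempotent $f$ of $\tb$, put
\[
Y_f=(fM|_{R\times C})_v\,e.
\]
Then $fM$ is stably isomorphic to $Y_f\otimes_{kC}kG$, and $\sEnd(Y_f)\cong f\tb f$. Moreover, there is an algebra homomorphism $\theta:\ZZ(b)\to\ZZ(\tb)$ such that each $z\in\ZZ(b)$ acts stably on $Y_f$ as $\theta(z)f$.
\end{lemma}

\begin{proof}
As $M$ is projective over $kG$, Lemma~\ref{BrauerQuotient} gives
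\begin{equation}\label{StableEnd}
\sEnd_{R\times G}(M)=\hat H^0(R,\End_{kG}(M))\cong\hat H^0(R,\tB)\cong k\tC\Br_{\tE}(1_{\tB}).
\end{equation}
In particular $\sEnd(\te M)\cong\tb$ is a non-zero indecomposable algebra, so $\Sigma_G(\te M)$ has exactly one element. This element is not $0$, because $M$ is free over $kR$. Hence it is the image of some $v\in V_E^+$ with $E\ne1$.

By Lemma~\ref{Localize}, the component $Y=(\te M|_{R\times C})_v$ has stable endomorphism algebra $\tb$. So there is exactly one block idempotent $e$ of $kC$ for which $Ye$ is not projective. By the second part of that lemma, $(E,e)$ is a Brauer pair of $B$.

By Proposition~\ref{Varieties}\ref{Rank}, a point $(E_1,e_1,v_1)$ is linked to $\tx$ if and only if $v_1\in\Sigma_{E_1}(\te Me_1)$. This holds precisely for the conjugates of $x=(E,e,v)$. The claims on $Y_f$ follow from \eqref{StableEnd} and Lemma~\ref{Localize} applied to $fM$. Finally, $\ZZ(b)$ acts on $Ye$ by central endomorphisms, and this defines $\theta$.
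\end{proof}

The bimodule $Y_f$ is defined up to projective summands. Hence, for a $b$-module $T$, the dimension of $Y_f\otimes_{kC}T$ is well defined modulo $p$.

\begin{lemma}\label{NonZero}
If $x$ and $\tx$ are linked, then $p\nmid\dim(Y_{\tj}\otimes_{kC}T)$ for some $b$-module $T$.
\end{lemma}

\begin{proof}
Let $(\tE_1,\te_1)$ be a full pair of $\tb$ with $\tE\le\tE_1$. It is also a full pair of $\tB$. By Lemma~\ref{Full}\ref{FullDim} for $\tB$, there is a $\tB$-module $\tilde L$ with $p\nmid\len(\te_1\tilde L)$. The same lemma for $\tb$ gives $p\nmid\dim\tj\tilde L$.

Put $L=M^*\otimes_{\tB}\tilde L$. Then $M\otimes_BL$ is the sum of $\tilde L$ and a projective module. So, up to free $kR$-modules,
\[
\tj\tilde L\cong\tj M\otimes_{kG}L\cong Y_{\tj}\otimes_{kC}eL.\qedhere
\]
\end{proof}

\begin{lemma}\label{Dimension}
Let $E\le G$ and $\tE\le\tG$ be elementary abelian, and let $Z\subseteq V_E$ be closed of dimension less than $\rk\tE$. Then the points $\tv$ such that $(\tv,v)\in V_{\tE\times E}(M)$ for some $v\in Z$ lie in a proper closed subset of $V_{\tE}$.

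In particular, if $(\tE,\te)$ is an elementary pair and $\tv$ lies outside a suitable proper closed subset of $V_{\tE}$, then every point $x$ linked to $(\tE,\te,\tv)$ satisfies $\rk E\ge\rk\tE$.
\end{lemma}

\begin{proof}
The homogeneous variety $V_{\tE\times E}(M)$ meets $V_{\tE}\times0$ only in $0$, so its projection to $V_E$ is finite. The preimage of $Z$ therefore has dimension less than $\rk\tE$. For the last claim, take $Z=V_E$ for each of the finitely many $E$ of smaller rank.
\end{proof}

\begin{lemma}\label{FullLinked}
Let $(\tE,\te)$ be a full pair of $\tB$. For $\tv$ outside a proper closed subset of $V_{\tE}$, every point $x$ linked to $(\tE,\te,\tv)$ is full and satisfies $\rk E=\rk\tE$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Dimension} we may assume that $\rk E\ge\rk\tE$. Let $(E_1,e_1)$ be a full pair of $b$ with $E\le E_1$. It is enough to prove that $\rk E_1\le\rk\tE$.

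Choose $j$ commuting with $E_1$, let $\tilde S$ be the simple $\tb$-module and consider the $kE_1$-module $X=jM^*\otimes_{k\tC}\tilde S$. The functor $jM^*\otimes_{k\tC}-$ is exact and preserves projectives. So, by Lemma~\ref{Full}\ref{FullNil}, the complexity of $X$ is at most $\rk\tE$.

Apply \eqref{TraceFormula} to $X$ at the point $v\in V_{E_1}$. By Lemma~\ref{NonZero} with the blocks interchanged, the coefficient of $\zeta(\tv)$ on the right-hand side is non-zero. Evaluations at distinct non-zero points of $V_{\tC}$ are linearly independent on the classes of positive degree. Hence some $\tr(\hat\zeta)$ is a non-zero polynomial function on $V_{E_1}$. By Lemma~\ref{TraceLemma} it vanishes outside $V_{E_1}(X)$. Thus $V_{E_1}(X)=V_{E_1}$, and $\rk E_1\le\rk\tE$.
\end{proof}

We can now determine $Y_{\tj}$ modulo $p$ as a projective $kC$-module. At a full point there is only one indecomposable projective $b$-module. The general case is reached by specialization from full points.

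\begin{proposition}\label{Heights}
If $x$ and $\tx$ are linked, there is an integer $c$ prime to $p$ such that
\[
\dim(Y_{\tj}\otimes_{kC}T)\equiv c\dim jT\bmod p\qquad\text{for all $b$-modules $T$}.
\]
\end{proposition}

\begin{proof}
Both dimensions define linear forms on the Grothendieck group of $b$ modulo $p$, and the first is non-zero by Lemma~\ref{NonZero}. So we take a $b$-module $T$ with $p\mid\dim jT$ and prove that $p\mid\dim(Y_{\tj}\otimes_{kC}T)$.

Let $(\tE_1,\te_1)$ be a full pair of $\tb$ with $\tE\le\tE_1$. We may assume that $\tj$ commutes with $\tE_1$ and that $f=\Br_{\tE_1}(\tj)$ satisfies $f\te_1=f$. We apply Lemma~\ref{Formula} to $T$ and the $(k\tE_1,kC)$-bimodule $N=\tj M$. Let $J$ be the homogeneous ideal of $H^{\ev}(C,k)$ consisting of the classes that vanish on $V_{E_0}$ for every elementary abelian $E_0\le C$ not containing $E$. We claim that $\tr(\hat\zeta)$ vanishes on $V_{\tE_1}$ for every homogeneous $\zeta\in J$.

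It suffices to check this at the points $w\in V_{\tE_1}^+$ outside the closed set of Lemma~\ref{FullLinked}. Restrict along such a point $w$. By \eqref{StableEnd} and Lemma~\ref{BrauerQuotient}, the $(kR,kG)$-bimodules $N$ and $fM$ are stably isomorphic.

Let $y\in\Sigma_C(N)$. By the Transfer Lemma, $y$ is the image of $v_1$ for some point $(E_1,e_1,v_1)$ of $B$ which is linked to $(\tE_1,\te_1,w)$ and has $E_1\le C$. This point is full. If $E\not\le E_1$, then $\zeta(y)=0$. Suppose that $E\le E_1$, so that $C_1=\Cen_G(E_1)$ is contained in $C$. By Lemma~\ref{Localize} applied to $C$, the component $N_y$ is stably isomorphic to $Y_1\otimes_{kC_1}kC$, where $Y_1=Y_1e_1$ is projective over $kC_1$. As $kC_1e_1$ has a unique simple module, $\dim(N_y\otimes_{kC}T)$ is congruent modulo $p$ to a multiple of $\len(e_1T)$.

This length is divisible by $p$. If $(E_1,e_1)$ is a Brauer pair of $b$, this is Lemma~\ref{Full}\ref{FullDim}. Otherwise $e_1\Br_{E_1}(e)=0$, and for a primitive idempotent $f_1$ of $kC_1e_1$ equation \eqref{TraceBrauer} gives
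\[
\len(e_1T)\cdot1_k=\tr_T(f_1e)=\tr_T(f_1\Br_{E_1}(e))=0.
\]
Thus all the terms of \eqref{TraceFormula} vanish at $w$, and the claim follows.

Now restrict along $\tv$ instead. By the claim,
\[
\sum_{y\in\Sigma_C(N)}\dim(N_y\otimes_{kC}T)\,\zeta(y)=0\qquad\text{for all }\zeta\in J.
\]
Since $v\in V_E^+$ and $E$ is central in $C$, the point $v$ is not a common zero of $J$. So some $\zeta\in J$ takes the value $1$ at $v$ and vanishes at the other points of $\Sigma_C(N)$. As $N_v$ is stably isomorphic to $Y_{\tj}$, the proof is complete.
\end{proof}

\section{Proofs of the main results}\label{SecProofs}

A block has trivial defect groups exactly when its stable category is zero, and then there is nothing to prove. So we keep the notation of Section~\ref{SecLinked}. Theorem~\ref{ThmA} is deduced from Proposition~\ref{Centers}, and Theorem~\ref{ThmB} from the stronger Theorem~\ref{LocalMorita}. The corollaries are proved at the end.

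\begin{proposition}\label{Centers}
If $x$ and $\tx$ are linked, then $\Zb(b)\cong\Zb(\tb)$.
\end{proposition}

\begin{proof}
Put $Y=Y_{\tj}$. Let $\tau:\End_{kC}(Y)\to k$ be the composite of $\lambda$ with the Hattori--Stallings trace of the projective $kC$-module $Y$. This form is symmetric, so it vanishes on $\Tr_1^R(\End_{kC}(Y))$. Hence it induces a symmetric form on $\sEnd(Y)\cong\tj\tb\tj$, which we also call $\tau$.

By Proposition~\ref{Heights} applied to the simple modules, the multiplicity of each indecomposable projective in $Y$ is congruent modulo $p$ to $c$ times its multiplicity in $jkC$. Therefore
\[
\tau(\theta(z)\tj)=c\,\lambda(zj)\qquad\text{for all }z\in\ZZ(b).
\]

Let $K$ be the ideal of those $z\in\ZZ(b)$ with $\Br_{\tP}(\theta(z))=0$. If $z\in K$, then $\theta(z)\tj$ is a sum of elements $\Tr_Q^{\tP}(a)$ with $Q<\tP$ and $a\in(\tj\tb\tj)^Q$. The group $\tP$ acts on $\tj\tb\tj$ by inner automorphisms, so $\tau$ vanishes on these elements. Lemma~\ref{Form} now gives $K\subseteq\ker\Br_P$.

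Thus $\Zb(b)$ is a quotient of $\ZZ(b)/K$, which embeds in $\Zb(\tb)$. By symmetry $\Zb(b)$ and $\Zb(\tb)$ have the same dimension, so the three algebras are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Let $E=\Omega_1(\ZZ(D))$, and let $(E,e)$ be the Brauer pair contained in a maximal Brauer pair $(D,e_D)$. Then $D$ is a defect group of $b$. The $p'$-group $I$ of Proposition~\ref{Blocks}\ref{Reduced} centralizes $E$, and hence it centralizes $\ZZ(D)$. So $\Zb(b)\cong k\ZZ(D)$.

By Lemmas~\ref{Transfer} and \ref{Dimension} with the blocks interchanged, we can choose $v$ such that $(E,e,v)$ is linked to a point $\tx$ with $\rk\tE\ge\rk E$. Write $\ZZ(\tP)=Z_0\times Z_1$, where $Z_0$ is the group of fixed points of $\tilde I$ and $Z_1=[\ZZ(\tP),\tilde I]$. Proposition~\ref{Centers} gives
\[
k\ZZ(D)\cong kZ_0\otimes(kZ_1)^{\tilde I}.
\]
We compare the minimal numbers of generators of these local algebras. On the left this number is $\rk E$. Since $\tE\le Z_0$, the factor $kZ_0$ already needs at least $\rk E$ generators. Hence $(kZ_1)^{\tilde I}=k$, that is, $Z_1=1$.

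Thus $k\ZZ(D)\cong k\ZZ(\tP)$. Abelian $p$-groups are determined by their modular group algebras \cite{Des}, so $\ZZ(D)\cong\ZZ(\tP)$. By Proposition~\ref{Blocks}\ref{LocalDefect} we may assume that $\tP=\Cen_{\tD}(\tE)$, and then $\ZZ(\tD)\le\ZZ(\tP)$. So $\ZZ(\tD)$ embeds in $\ZZ(D)$, and by symmetry the two groups are isomorphic.
\end{proof}

We turn to Theorem~\ref{ThmB}. By a \emph{subquotient} of an algebra we mean a quotient of a subalgebra.

\begin{proposition}\label{Subquotient}
Let $(E,e)$ and $(\tE,\te)$ be full pairs of $B$ and $\tB$ with $\rk E=\rk\tE$. There is a proper closed subset $\tilde Z$ of $V_{\tE}$ with the following property: if $(E,e,v)$ and $(\tE,\te,\tv)$ are linked and $\tv\notin\tilde Z$, then $k\tP$ is a subquotient of $kP$.
\end{proposition}

\begin{proof}
We may assume that there are linked points $(E,e,v)$ and $(\tE,\te,\tv)$. Put $r=\rk E$ and, for a graded vector space $\Lambda$, set
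\[
\gamma(\Lambda)=\limsup_{n\to\infty}\ n^{-r}\sum_{i\le n}\dim\Lambda^i.
\]
This number does not change under shifts of degree. On finitely generated graded modules of Krull dimension at most $r$ over a cohomology ring, $\gamma$ is finite and additive, and it vanishes exactly when the dimension is less than $r$. Put
\[
W=\Nor_G(E,e)/C,\qquad m=|W|,\qquad h=\gamma(H^*(P,k)),
\]
and define $\tilde W$, $\tilde m$ and $\tilde h$ in the same way. Let $S$ be the simple $b$-module, let $f$ be a primitive idempotent of $\tb$ and put
\[
U=M\otimes_{kC}S,\qquad X=fU.
\]
By Lemma~\ref{Full}\ref{FullNil}, $X$ is a $k\tP$-module, compatibly with the action of $\tE$, and
\[
\Lambda:=\Ext^*_{k\tP}(X,X)\cong\Ext^*_{k\tC}(\te U,\te U).
\]
In the first three steps we prove that
\begin{equation}\label{Chain}
m^2\tilde h\ \le\ \gamma(\Lambda)\ \le\ \tilde m\,\gamma(\Ext^*_{k\tG}(U,U))\ \le\ \tilde m\,m\,h.
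\end{equation}

\textbf{Step 1}: the last inequality.
Let $L=kG\otimes_{kC}S$. The module $U$ is the image of the summand $1_BL$ of $L$ under the stable equivalence. Hence $\gamma(\Ext^*_{k\tG}(U,U))$ is at most
\[
\gamma(\Ext^*_{kG}(L,L))=\gamma(\Ext^*_{kC}(S,L)).
\]
Decompose $L|_C$ by Mackey's formula. The double cosets in $\Nor_G(E,e)$ give $m$ copies of $S$, and $\Ext^*_{kC}(S,S)\cong H^*(P,k)$. The other double cosets in $\Nor_G(E)$ give modules in other blocks. The variety of the summand belonging to $g\notin\Nor_G(E)$ meets $V_E$ inside $V_{E\cap gEg^{-1}}$, so this summand does not contribute to $\gamma$.

\textbf{Step 2}: the middle inequality.
Let $A=H^{\ev}(\tC,k)$ and let $\mathfrak p$ be the prime ideal of $A$ defining $V_{\tE}$. The $A$-module $\Lambda$ is supported in $V_{\tE}$. Let $\Lambda_0$ be the submodule of the elements annihilated by some element of $A\setminus\mathfrak p$; then $\gamma(\Lambda_0)=0$. The group $\tilde W$ acts compatibly on $A$ and $\Lambda$.

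View $\Lambda$ as a summand of $H^*(\tC,\End_k(U))$, and let $\rho:\Ext^*_{k\tG}(U,U)\to\Lambda$ be restriction followed by projection. We claim that
\begin{equation}\label{Mackey}
\rho(\cores\xi)\equiv\sum_{w\in\tilde W}w\xi\mod\Lambda_0\qquad\text{for all }\xi\in\Lambda.
\end{equation}
Indeed, in Mackey's formula the terms for $g\in\Nor_{\tG}(\tE)\setminus\Nor_{\tG}(\tE,\te)$ are annihilated by the projection. The term for $g\notin\Nor_{\tG}(\tE)$ comes, by an $A$-linear map, from $H^*(\tC\cap g\tC g^{-1},\End_k(g\te U))$. This $A$-module is supported in the image of $V_{\tC\cap g\tE g^{-1}}$, which does not contain $V_{\tE}$. This proves \eqref{Mackey}.

The orbit of $\tv$ under $\tilde W$ is free. So there are homogeneous elements $\omega_1,\dots,\omega_{\tilde m}$ of $A$ such that $\Delta=\det(w\omega_i)_{i,w}$ does not vanish at $\tv$. Apply \eqref{Mackey} to the elements $\omega_i\xi$ and use Cramer's rule. This gives
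\[
\Delta\Lambda\subseteq\Lambda_0+\sum_{i=1}^{\tilde m}\Delta_i\operatorname{Im}\rho,
\]
where the cofactors $\Delta_i$ are homogeneous. Multiplication by $\Delta$ is injective on $\Lambda/\Lambda_0$, so $\gamma(\Lambda)\le\tilde m\,\gamma(\operatorname{Im}\rho)$.

\textbf{Step 3}: the first inequality.
Restrict $N=fM$ along $\tv$ and decompose it over $R\times C$. If $y\notin V_E$, then $N_y\otimes_kS$ is projective, so $N_y\otimes_{kC}S$ is free over $kR$. The points of $\Sigma_C(N)$ in $V_E$ are the $v^g$ with $g\in\Nor_G(E)$, and $N_{v^g}$ is stably isomorphic to $Y_fg$, which lies in the block $e^g$. Hence, up to a free module,
\begin{equation}\label{Decomposition}
X|_R=\bigoplus_{w\in W}X_w,\qquad X_w=N_{v^w}\otimes_{kC}S.
\end{equation}

For each $w\in W$ choose a representative $g$ and a linear bijection $\varphi:S\to S$ with $\varphi(cs)=gcg^{-1}\varphi(s)$ for all $c\in C$ and $s\in S$. Then
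\[
\sigma_w:X\to X,\qquad n\otimes s\mapsto ng^{-1}\otimes\varphi(s),
\]
is an automorphism of $k\tP$-modules. Stably over $kR$, it maps $X_{w'}$ onto $X_{w'w^{-1}}$. In particular, all the $X_w$ are stably isomorphic to $Y_f\otimes_{kC}S$. Their common dimension modulo $p$, say $d$, is non-zero by Lemma~\ref{NonZero}, because $Y_{\tj}$ is stably a sum of copies of $Y_f$.

Choose homogeneous classes $\zeta_1,\dots,\zeta_m\in H^{\ev}(C,k)$ of positive degree such that the matrix $(\zeta_i(v^w))_{i,w}$ is invertible. Let $\hat\zeta_i\in\Lambda$ be the classes they induce, and put
\[
a_{i,w}=\hat\zeta_i\sigma_w,\qquad a'_{i,w}=\sigma_w^{-1}\hat\zeta_i.
\]
If $w\ne w'$, then $\sigma_w\sigma_{w'}^{-1}$ has no diagonal component with respect to \eqref{Decomposition}. So Lemmas~\ref{TraceLemma} and \ref{Formula} give
\[
\tr(a_{i,w}\,a'_{l,w'})(\tv)=
\begin{cases}
d\sum_{s\in W}\zeta_i(v^s)\zeta_l(v^s),&\text{if }w=w';\\
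0,&\text{otherwise.}
\end{cases}
\]
Hence the determinant of the $m^2\times m^2$ matrix $(\tr(a_{i,w}a'_{l,w'}))$ over $H^{\ev}(\tP,k)$ does not vanish at $\tv$. This determinant annihilates the kernel of the map
\[
\alpha:\bigoplus_{i,w}H^*(\tP,k)\longrightarrow\Lambda,\qquad(\mu_{i,w})\longmapsto\sum\mu_{i,w}a_{i,w}.
\]
Since $V_{\tP}=V_{\tE}$ is irreducible of dimension $r$, we get $\gamma(\ker\alpha)=0$. This completes the proof of \eqref{Chain}.

\textbf{Step 4}: the choice of $\tilde Z$.
By \eqref{Chain} we have $m\tilde h\le\tilde mh$, and the opposite inequality holds by symmetry. So equality holds throughout \eqref{Chain}, and $\gamma(\operatorname{coker}\alpha)=0$.

In large degrees, $\alpha$ is induced by a homomorphism of $k\tP$-modules
\[
\bigoplus_{i,w}\Omega^{\deg\zeta_i}k\longrightarrow\End_k(X).
\]
The cohomology of its cone has Krull dimension less than $r$. As $\tP$ is a $p$-group, the variety of the cone is a proper subset of $V_{\tE}$. Let $\tilde Z$ be the union of this variety and the closed set given by Proposition~\ref{Varieties}\ref{Generic} for $X$. Since the degrees of the $\zeta_i$ are even, after restriction along any point outside $\tilde Z$ we have
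\begin{equation}\label{EndTrivial}
\End_k(X|_R)\cong k^{m^2}\oplus(\text{free}).
\end{equation}

\textbf{Step 5}: conclusion.
Now let $(E,e,v)$ and $(\tE,\te,\tv)$ be any linked points with $\tv\notin\tilde Z$. The decomposition \eqref{Decomposition} holds for them too. Together with \eqref{EndTrivial} it shows that $\End_k(X_1)\cong k\oplus(\text{free})$. An indecomposable $kR$-module of dimension $i$ has a stable endomorphism algebra of dimension $\min(i,p-i)$. Therefore $X_1$ is stably isomorphic to $k$ or to $\Omega k$.

Using the Morita equivalence between $b$ and $kP$, we regard $Y_f$ as a $(kR,kP)$-bimodule, free over $kP$. Let $Y$ be the projective-free part of $Y_f$ or of $\Omega Y_f$, chosen so that $Y\otimes_{kP}k$ is stably isomorphic to $k$. Then $\sEnd(Y)\cong f\tb f\cong k\tP$.

The $kR$-module $Y\otimes_{kP}k$ is isomorphic to $Y\sum_{g\in P}g$. If it had a free summand, the sum of the elements of $R\times P$ would not annihilate $Y$, and $Y$ would have a free summand. Hence $Y\otimes_{kP}k=k$, and $Y$ is free of rank one over $kP$. Consequently
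\[
k\tP\cong\hat H^0(R,\End_{kP}(Y))
\]
is a subquotient of $\End_{kP}(Y)\cong kP$.
\end{proof}

\begin{theorem}\label{LocalMorita}
For every full pair $(\tE,\te)$ of $\tB$ there is a full pair $(E,e)$ of $B$ such that $E\cong\tE$ and $kP\cong k\tP$. In particular, the blocks $k\Cen_G(E)e$ and $k\Cen_{\tG}(\tE)\te$ are Morita equivalent.
\end{theorem}

\begin{proof}
There are finitely many full pairs $(E,e)$ of $B$ with $\rk E=\rk\tE$. For each of them, Proposition~\ref{Subquotient} provides a proper closed subset $\tilde Z\subseteq V_{\tE}$ and, with the blocks interchanged, a proper closed subset $Z\subseteq V_E$.

Choose $\tv\in V_{\tE}^+$ outside all the sets $\tilde Z$, outside the sets that Lemma~\ref{Dimension} associates with the sets $Z$, and outside the closed set of Lemma~\ref{FullLinked}. Let $(E,e,v)$ be linked to $(\tE,\te,\tv)$. Then $(E,e)$ is full, $\rk E=\rk\tE$ and $v\notin Z$. So each of $kP$ and $k\tP$ is a subquotient of the other, and they are isomorphic. The last claim follows from Lemma~\ref{Full}\ref{FullNil}.
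\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Let $(E,e)$ be the Brauer pair contained in a maximal Brauer pair $(D,e_D)$. By Proposition~\ref{Blocks}\ref{LocalDefect}, $\Cen_D(E)$ is a defect group of $b$. Since $p$ is odd, a theorem of Alperin \cite[III.12.1]{Hup} shows that $E$ contains all the elements of order $p$ of $\Cen_D(E)$. So $(E,e)$ is full. Apply Theorem~\ref{LocalMorita} with the blocks interchanged. By Proposition~\ref{Blocks}\ref{LocalDefect}, after conjugation we have $\tE\le\tD$ and $\tP=\Cen_{\tD}(\tE)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorC}]
Theorem~\ref{ThmB} with $E=\Omega_1(D)$ gives $kD\cong k\Cen_{\tD}(\tE)$. As $|D|=|\tD|$, this centralizer is $\tD$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorD}]
Metacyclic $p$-groups are determined by their group algebras over every field of characteristic $p$. This is proved in \cite{MS}, extending work of Bagi\'nski and Sandling. So, by Corollary~\ref{CorC}, we may assume that $D$ is not $p$-central. Then $D$ is non-abelian and $\ZZ(D)$ is cyclic. By Theorem~\ref{ThmA} the same holds for $\tD$.

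We first show that $\tD$ is metacyclic, using the basic properties of regular $p$-groups \cite[III.10]{Hup}. The group $D$ is regular and has a basis $g,h$, with orders $p^s\ge p^t$. Thus
\[
E=\Omega_1(D)=\GEN{g^{p^{s-1}},h^{p^{t-1}}}.
\]
Let $p^d$ be the order of $[g,h]$. Then $d\le t$, and $d<s$ because $D'\le\mho_1(D)$. By regularity, each of $g^{p^i}$ and $h^{p^i}$ is central if and only if $i\ge d$. Since $E$ is not central, $d=t<s$. So $\Cen_D(E)=\GEN{h}\mho_1(D)$ has index $p$ and exponent $p^{s-1}$.

By Theorem~\ref{ThmB} and \cite{MS}, the group $\tD$ has a subgroup $Q\cong\Cen_D(E)$, necessarily of index $p$. The exponent is a Morita invariant \cite{Kul}, so $\tD$ has an element of order $p^s$. Its $p$-th power lies in $Q\setminus\mho_1(Q)$. As $|Q:\mho_1(Q)|\le p^2$, we obtain $|\tD:\mho_1(\tD)|\le p^2$. Hence $\tD$ is metacyclic \cite[III.11.4]{Hup}.

For odd $p$, a block with a non-abelian metacyclic defect group is nilpotent if it has only one simple module. Otherwise its defect group is a semidirect product of two cyclic groups; see \cite[Theorem~8.8]{Sam}. So either both $B$ and $\tB$ are nilpotent, or both $D$ and $\tD$ are such semidirect products.

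In the first case $kD\cong k\tD$, and so $D\cong\tD$. In the second case the actions are faithful, because the centers are cyclic. For given $a$ and $c$, there is at most one faithful semidirect product $C_{p^a}\rtimes C_{p^c}$ up to isomorphism. It has order $p^{a+c}$ and its center has order $p^{a-c}$. Thus $D\cong\tD$ by Theorem~\ref{ThmA}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorE}]
Let $k$ be the algebraic closure of $F$. The principal block of $kG$ is isomorphic to a block of $k\tG$. The defect groups of the latter have order $|G|_p=|\tG|_p$, so they are Sylow $p$-subgroups of $\tG$. Now apply Theorem~\ref{ThmA}.
\end{proof}

\end{document}
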